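\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LH}{{\mathcal L}(H)}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\dom}{dom}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The subspace perturbation problem]{Disks, median points, and the
subspace perturbation problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if the spectrum of a self-adjoint operator consists of two sets
at distance $d$, interlaced in any way, then a bounded perturbation $V$ with
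$\|V\|<d/2$ turns the two spectral subspaces by an angle of at most
$\pi\|V\|/(2d)$. The bound is attained for every value of $\|V\|$, and $V$
need not be self-adjoint. For self-adjoint $V$, this answers affirmatively a
question of V.~Kostrykin, K.A.~Makarov and A.K.~Motovilov (2003).
\end{abstract}

\maketitle

\section{Introduction and the main results.}

Let $A$ be a self-adjoint operator, bounded or not, on a complex Hilbert
space $H$. We assume that
\[
 \spec(A)=\sigma\cup\Sigma,\qquad d=\dist(\sigma,\Sigma)>0,
\]
where $\sigma$ and $\Sigma$ are nonempty closed sets. The number of gaps
between them is arbitrary, and may be infinite. We write $P$ for the spectral
projection of $A$ associated with $\sigma$, and we set $P^\perp=I-P$ and
$J=P-P^\perp$.

\medskip
\noindent{\bf Spectral subspaces and angles.}
The \emph{maximal angle} between closed subspaces $L$ and $M$, with orthogonal
projections $P_L$ and $P_M$, is
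\[
 \theta(L,M)=\arcsin\|P_L-P_M\|\in[0,\pi/2].
\]
It satisfies the triangle inequality \cite{brown}. One has
$\theta(L,M)<\pi/2$ exactly when $M$ is the graph $\{x+Kx: x\in L\}$ of a
bounded operator $K:L\to L^\perp$, and then $\tan\theta(L,M)=\|K\|$; see
\cite{kmmR}.

Let $V\in\LH$ be a bounded operator, let $v=\|V\|$, and let $B=A+V$. Denote by
$\sigma_v$ and $\Sigma_v$ the closed $v$-neighborhoods of $\sigma$ and $\Sigma$
in $\C$. By a Neumann series, $\spec(B)\subset\sigma_v\cup\Sigma_v$. These two
sets are at positive distance if $v<d/2$. The $2\times2$ example $A=\frac d2J$,
$V=-A$ shows that the spectral separation can be lost at $v=d/2$.

\medskip
\noindent{\bf The problem.}
Suppose that $V$ is self-adjoint with $v<d/2$, and let $Q$ be the spectral
projection of $B$ associated with $\sigma_v$. If the convex hull of one of the
sets $\sigma$, $\Sigma$ misses the other, the $\sin2\theta$ theorem of Davis
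and Kahan \cite{daka} bounds the angle between $\Ran P$ and $\Ran Q$ by
$\frac12\arcsin(2v/d)$. For interlaced sets the known estimates lose a factor
$\pi/2$ \cite{bdm,mceachin}, and they give no information when $v$ is near
$d/2$. Kostrykin, Makarov and Motovilov \cite{kmm03} asked the following
question, known as the \emph{subspace perturbation problem}:
\[
 \text{does $\|V\|<d/2$ always imply $\|P-Q\|<1$\,?}
\]
They obtained the conclusion for $v<cd$ with $c=2/(2+\pi)=0.3889\ldots$ The
constant was raised to $0.4323\ldots$ by Makarov and Seelmann \cite{mase}, to
$0.4541\ldots$ by Albeverio and Motovilov \cite{almo}, and to $0.4548\ldots$ by
Seelmann \cite{se18}. The last value is the best one known to us.

For perturbations which are not self-adjoint, angle estimates for interlaced
sets were given in \cite{ams}, for off-diagonal $J$-self-adjoint $V$ with
$v<d/\pi$. Motovilov and Shkalikov \cite{mosh} proved that, for $v<d/2$, the
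Riesz subspaces attached to a sequence of $d$-separated spectral segments form
an unconditional basis.

\medskip
\noindent{\bf The main result.}
We answer the question, determine the largest possible angle, and remove the
assumption that $V$ is self-adjoint.

\begin{theorem}\label{main}
Let $V\in\LH$ satisfy $v=\|V\|<d/2$, and let $B=A+V$. There is a bounded
idempotent $\Pi$, commuting with the resolvent of $B$, such that the parts of
$B$ in $\Ran\Pi$ and $\Ker\Pi$ have their spectra in $\sigma_v$ and $\Sigma_v$
respectively, and
\begin{equation}\label{angles}
 \theta(\Ran P,\Ran\Pi)\le\frac\pi2\,\frac vd,\qquad
 \theta(\Ker P,\Ker\Pi)\le\frac\pi2\,\frac vd .
\end{equation}
Moreover, $\|\Pi\|\le1/\cos(\pi v/d)$. If $A$ is bounded, $\Pi$ is the Riesz
projection of $B$ for $\sigma_v$. If $V$ is self-adjoint, then $\Pi=Q$, so that
\[
 \|P-Q\|\le\sin\frac{\pi v}{2d}<\frac1{\sqrt2}.
\]
For all $d>0$ and $v\in(0,d/2)$, equality holds in \eqref{angles} for some $A$
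and some self-adjoint $V$.
\end{theorem}

\noindent{\bf Disks of variable radius.}
The set $\sigma_v\cup\Sigma_v$ is a union of disks of equal radius. The
argument which solves the problem works equally well when the radius depends on
the center.

\begin{theorem}\label{disks}
Let $A$ be bounded, and let $\rho:\spec(A)\to(0,\infty)$ be a continuous
function with
\begin{equation}\label{sep}
 \rho(a)+\rho(b)\le|a-b|\qquad(a\in\sigma,\ b\in\Sigma).
\end{equation}
Let $X_\sigma$ and $X_\Sigma$ be the unions of the open disks
$\{|z-\lambda|<\rho(\lambda)\}$ over $\lambda\in\sigma$ and
$\lambda\in\Sigma$. Suppose that $V\in\LH$ satisfies
\begin{equation}\label{rel}
 \|\rho(A)^{-1/2}\,V\rho(A)^{-1/2}\|\le k,\qquad 0<k<1.
\end{equation}
Then $\spec(A+V)$ lies in the disjoint union $X_\sigma\cup X_\Sigma$, and the
Riesz projection $\Pi$ of $A+V$ for $X_\sigma$ satisfies
\[
 \tan\theta(\Ran P,\Ran\Pi)\le k,\qquad \tan\theta(\Ker P,\Ker\Pi)\le k .
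\]
\end{theorem}

Taking $\rho=d/2$ and $k=2v/d$, we see that both angles are less than $\pi/4$
whenever $v<d/2$. If $A$ is positive and invertible, we may take instead
$\rho(\lambda)=\eta\lambda$, where $\eta=\min_{a\in\sigma,b\in\Sigma}|a-b|/(a+b)$
is the relative gap. This bounds the tangents by
$\|A^{-1/2}VA^{-1/2}\|/\eta$, provided that this number is less than $1$.

\medskip
\noindent{\bf Semidefinite and off-diagonal perturbations.}
For two classes of self-adjoint perturbations the gaps stay open beyond
$v=d/2$, and the same question has been studied there. For $V\ge0$ the natural
threshold is $v<d$, and $\|P-Q\|<1$ was proved in \cite{se19} for
$v<0.9096\ldots d$. For \emph{off-diagonal} $V$, meaning
$PVP=P^\perp VP^\perp=0$, the natural threshold is $v<\sqrt3\,d/2$
\cite{kmm07}. The best constant known to us in that case is $0.6940\ldots$
\cite{se16}.

\begin{corollary}\label{cor}
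Let $V\in\LH$ be self-adjoint.

{\rm(a)} If $mI\le V\le MI$ with $M-m<d$, then the spectral projection $Q$ of
$A+V$ for $\sigma+[m,M]$ satisfies
$\theta(\Ran P,\Ran Q)\le\pi(M-m)/(4d)$.

{\rm(b)} If $V$ is off-diagonal and
$\|V\|<\frac{3-\sqrt2}2\,d=0.7928\ldots d$, then the spectral projection $Q$ of
$A+V$ for $\{t\in\R:\dist(t,\sigma)<d/2\}$ satisfies $\|P-Q\|<1$.
\end{corollary}

Part (a) settles the semidefinite problem. Part (b) is only an improvement: we
do not know whether its constant can be replaced by $\sqrt3/2$.

\medskip
\noindent{\bf Outline of the proof and organization of the paper.}
Part of our proof parallels the method of Badea, Beckermann and Crouzeix \cite{bbc}
for intersections of spectral disks. They split the Cauchy kernel into a
positive kernel and a residual. The positive part is summed by a
Cauchy--Schwarz argument. The residuals are combined on median lines between
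the disks, which are defined through the Carath\'eodory metric.

In our situation, the midpoint $c$ of each gap between $\sigma$ and $\Sigma$
gives a disk $\{|z-c|\ge d/2-v\}$ of the Riemann sphere which is spectral for
$B$. However, the constants of \cite{bbc}, and the more recent ones of
\cite{tsikalas}, grow with the number of disks. We therefore use a similar
splitting and summation instead of applying the theorem.

\medskip
\noindent{\it Convention.} The operator $A$ is bounded in Sections
\ref{s2}--\ref{s4}. The estimates do not involve $\|A\|$, and we pass to
unbounded operators in Section \ref{s5}.

\medskip
\noindent{\it Splitting the Cauchy kernel.} For a real point $p$ in a gap we
write
\[
 (p-B)^{-1}=\nu(p)+E(p).
\]
The residual $\nu(p)$ is a function of $A$. The term $E(p)$ is dominated by a
positive kernel $\mu(p)$, which is also a function of $A$. Combinations of such
kernels with positive weights can then be estimated with no loss.

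\medskip
\noindent{\it Median points.} We choose the weights so that the resulting
rational function $h$ has alternately a zero and a pole at the median points of
the gaps. The summed residuals then have the sign of $J$, and they exceed the
summed positive kernels in modulus. Thus $Jh(B)$ is strictly accretive, and
this keeps the angles below $\pi/4$.

\medskip
Section \ref{s2} contains the splitting and a lemma on graphs. Theorem
\ref{disks} is proved in Section \ref{s3}. In Section \ref{s4} we pass from the
bound $\pi/4$ to the sharp bound, using a nonlinear form of Bohr's inequality.
Unbounded operators, the case of equality and Corollary \ref{cor} are treated
in Section \ref{s5}.

\section{Two preliminary lemmas}\label{s2}

For $E,R\in\LH$ with $R\ge0$, we write $E\prec R$ if
\[
 |\langle Ex,y\rangle|\le\langle Rx,x\rangle^{1/2}\langle Ry,y\rangle^{1/2}
 \qquad(x,y\in H).
\]
By the Cauchy--Schwarz inequality, if $E_j\prec R_j$ and $w_j\ge0$ for finitely
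many $j$, then
\begin{equation}\label{cs}
 \sum w_jE_j\prec\sum w_jR_j .
\end{equation}
This is the mechanism of \cite[Lemmas 2.1 and 2.2]{bbc}.

In the next lemma and its corollary, $A$ is any bounded self-adjoint operator,
$\rho$ is positive and continuous on $\spec(A)$, and $V$ satisfies \eqref{rel}.
We set
\[
 B=A+V,\qquad A_\pm=A\pm k\rho(A).
\]
A real number $p$ is called \emph{admissible} if $|p-\lambda|\ge\rho(\lambda)$
for all $\lambda\in\spec(A)$.

\begin{lemma}\label{split}
If $p$ is admissible, then $p-B$ and $p-A_\pm$ are invertible, and
$(p-B)^{-1}-\nu(p)\prec\mu(p)$, where
\begin{align*}
 \nu(p)&=\tfrac12\big((p-A_+)^{-1}+(p-A_-)^{-1}\big),\\
 \mu(p)&=\tfrac12\big((p-A_+)^{-1}-(p-A_-)^{-1}\big)
        =k\rho(A)\big((p-A)^2-k^2\rho(A)^2\big)^{-1}\ge0 .
\end{align*}
\end{lemma}

\begin{proof}
Put $T=(p-A)\rho(A)^{-1}$ and $W=\rho(A)^{-1/2}V\rho(A)^{-1/2}$. Then $T$ is
self-adjoint, $T^2\ge I$ and $\|W\|\le k<1$. Hence $T-W$, $T\pm k$ and
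$\Delta=(T^2-k^2)^{1/2}$ are invertible. We have
\[
 (T-W)^{-1}-T\Delta^{-2}=\Delta^{-2}(TW-k^2)(T-W)^{-1}
 =k\,\Delta^{-1}Z\Delta^{-1},
\]
where $Z=k^{-1}\Delta^{-1}(TW-k^2)(T-W)^{-1}\Delta$. For any $y,w\in H$, the
mixed terms cancel on expanding the squares in the identity
\[
 k^2\|\Delta^{-1}(Ty-w)\|^2-\|\Delta^{-1}(Tw-k^2y)\|^2=k^2\|y\|^2-\|w\|^2 .
\]
For $w=Wy$ the right-hand side is nonnegative. Thus $\|Zu\|\le\|u\|$ for
$u=\Delta^{-1}(T-W)y$, and every $u\in H$ has this form. It follows that
\[
 (T-W)^{-1}-T\Delta^{-2}\prec k\Delta^{-2}.
\]
Multiplying on both sides by $\rho(A)^{-1/2}$ gives the statement.
\end{proof}

\begin{rem}
The lemma is an instance of the classical fact that fractional linear maps
preserve operator balls; see \cite{shmulyan}. For self-adjoint $V$ it amounts
to the operator monotonicity of the resolvent. At the spectral point $\lambda$,
the kernel $\mu(p)$ has the value $r/(|p-\lambda|^2-r^2)$ with
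$r=k\rho(\lambda)$. This is the Carath\'eodory density at $p$ of the disk
$\{|z-\lambda|\ge r\}$, the quantity which defines the median lines in
\cite{bbc}.
\end{rem}

\begin{corollary}\label{herglotz}
Let
\begin{equation}\label{form}
 h(z)=\alpha z+\beta+\sum_j\frac{w_j}{p_j-z},\qquad
 \alpha\ge0,\quad\beta\in\R,\quad w_j>0,
\end{equation}
with finitely many poles $p_j$, all admissible. Then $h(B)=C+E$ with
$E\prec R$, where
\[
 C=\tfrac12\big(h(A_+)+h(A_-)\big),\qquad
 R=\tfrac12\big(h(A_+)-h(A_-)\big)\ge0 .
\]
\end{corollary}

\begin{proof}
For $h(z)=z$, the assertion is $V\prec k\rho(A)$, which is \eqref{rel}. For
constants it is trivial, and for $h(z)=1/(p_j-z)$ it is Lemma \ref{split}. Now
add, using \eqref{cs}.
\end{proof}

The second lemma is a standard piece of Krein space geometry.

\begin{lemma}\label{graph}
Let $\Pi$ be a bounded idempotent and let $0\le\tau<1$. Suppose that
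\begin{equation}\label{cones}
 \|P^\perp x\|\le\tau\|Px\|\quad(x\in\Ran\Pi),\qquad
 \|Px\|\le\tau\|P^\perp x\|\quad(x\in\Ker\Pi).
\end{equation}
Then $\Ran\Pi$ and $\Ker\Pi$ are the graphs of operators $K_0:\Ran P\to\Ker P$
and $K_1:\Ker P\to\Ran P$ of norm at most $\tau$. The operator $P\Pi$ is
invertible on $\Ran P$, and
\begin{equation}\label{K}
 K_0=P^\perp\Pi\,\big(P\Pi|_{\Ran P}\big)^{-1},\qquad
 \|\Pi\|\le\frac{1+\tau^2}{1-\tau^2}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{cones}, the subspaces $L_0=P\Ran\Pi$ and $L_1=P^\perp\Ker\Pi$ are
closed, and $\Ran\Pi$ and $\Ker\Pi$ are graphs of operators $K_0$ on $L_0$ and
$K_1$ on $L_1$, of norm at most $\tau$. Let $u\in\Ran P$, and write
\[
 \Pi u=x+K_0x,\qquad u-\Pi u=y+K_1y,\qquad x\in L_0,\ y\in L_1 .
\]
Comparing components gives $y=-K_0x$ and $u=x-K_1K_0x$. If $u\perp L_0$, then
$0=|\langle u,x\rangle|\ge(1-\tau^2)\|x\|^2$, so $u=0$. Therefore
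$L_0=\Ran P$, and by symmetry $L_1=\Ker P$. The same formulas show that
$P\Pi|_{\Ran P}=(I-K_1K_0)^{-1}$, and they give the expression for $K_0$.

Let $\vartheta=\arctan\tau<\pi/4$. For unit vectors $x_0\in\Ran\Pi$ and
$x_1\in\Ker\Pi$, we have $\|P^\perp x_0\|=\sin\vartheta_0$ and
$\|Px_1\|=\sin\vartheta_1$ with $\vartheta_0,\vartheta_1\in[0,\vartheta]$. So
$|\langle x_0,x_1\rangle|\le\sin(\vartheta_0+\vartheta_1)\le\sin2\vartheta$.
Hence $\|x_0+\zeta x_1\|\ge\cos2\vartheta$ for every $\zeta\in\C$, which means
that $\|\Pi\|\le1/\cos2\vartheta=(1+\tau^2)/(1-\tau^2)$.
\end{proof}

\section{The case of bounded operators: proof of Theorem \ref{disks}}\label{s3}

The sets $X_\sigma$ and $X_\Sigma$ are disjoint by \eqref{sep}. The
factorization
\[
 z-B=\rho(A)^{1/2}\big((z-A)\rho(A)^{-1}-\rho(A)^{-1/2}V\rho(A)^{-1/2}\big)
 \rho(A)^{1/2}
\]
shows that
\begin{equation}\label{incl}
 \spec(B)\subset\bigcup_{\lambda\in\spec(A)}\{z:|z-\lambda|\le k\rho(\lambda)\}.
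\end{equation}
In particular, $\Pi$ is well defined.

\medskip
\noindent{\it The median points.}
Call a bounded component $(s,t)$ of $\R\setminus\spec(A)$ a \emph{mixed gap} if
one endpoint is in $\sigma$ and the other is in $\Sigma$. Mixed gaps have
length at least $d$, so they are finite in number. There is one between any
point of $\sigma$ and any point of $\Sigma$. For a mixed gap $(s,t)$, set
\[
 s'=\max_{\lambda\in\spec(A),\ \lambda\le s}(\lambda+\rho(\lambda)),\qquad
 t'=\min_{\lambda\in\spec(A),\ \lambda\ge t}(\lambda-\rho(\lambda)).
\]
Suppose for instance that $s\in\sigma$ and $t\in\Sigma$. If $b\in\Sigma$ and
$b<s$, then $b+\rho(b)<s<s'$ by \eqref{sep}. So the maximum is attained in
$\sigma$. Likewise the minimum is attained in $\Sigma$. Applying \eqref{sep}
again, we get $s<s'\le t'<t$. The \emph{median point} $(s'+t')/2$ of the gap is
therefore admissible.

Let $c_1<\dots<c_m$ be the median points. They cut $\R$ into $m+1$ intervals,
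and the parts of $\spec(A)$ in these intervals belong alternately to $\sigma$
and to $\Sigma$. Since the theorem is symmetric in the two sets, we may assume
that the last interval meets $\sigma$. Define
\[
 h(z)=\frac{(z-c_m)(z-c_{m-2})\cdots}{(z-c_{m-1})(z-c_{m-3})\cdots}.
\]
This function is positive on the intervals which meet $\sigma$, and negative on
those which meet $\Sigma$. At each pole it passes from positive values on the
left to negative values on the right. At infinity it behaves like $z$ or like
$1$. Its partial fraction expansion thus has the form \eqref{form}.

For $\lambda\in\spec(A)$, the points $\lambda_\pm=\lambda\pm k\rho(\lambda)$
lie in the same interval as $\lambda$. By compactness there is $\varepsilon>0$
such that
\begin{equation}\label{signs}
 h(a_-)\ge\varepsilon\quad(a\in\sigma),\qquad
 h(b_+)\le-\varepsilon\quad(b\in\Sigma).
\end{equation}

\medskip
\noindent{\it Accretivity.}
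Write $h(B)=C+E$ as in Corollary \ref{herglotz}. The symmetry $J$ commutes with
$C$ and $R$, so $|\langle Ex,Jx\rangle|\le\langle Rx,x\rangle$. The operator
$JC-R$ equals $h(A_-)$ on $\Ran P$ and $-h(A_+)$ on $\Ker P$. By \eqref{signs},
\begin{equation}\label{accr}
 \Re\langle Jh(B)x,x\rangle\ge\langle(JC-R)x,x\rangle\ge\varepsilon\|x\|^2
 \qquad(x\in H).
\end{equation}

We also apply Corollary \ref{herglotz} in dimension one, to the operator
$\lambda$ and the perturbation $z-\lambda$. This gives
\[
 h(\lambda_-)\le\Re h(z)\le h(\lambda_+)\qquad
 \text{if }|z-\lambda|\le k\rho(\lambda).
\]
By \eqref{incl}, \eqref{signs} and the spectral mapping theorem, the spectrum
of $h(B)|_{\Ran\Pi}$ lies in $\{\Re z\ge\varepsilon\}$. Similarly, that of
$h(B)|_{\Ker\Pi}$ lies in $\{\Re z\le-\varepsilon\}$.

\medskip
\noindent{\it The angles.}
We now use Lyapunov's argument, as in \cite{dakr}. Let $x\in\Ran\Pi$, and put
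$x(t)=e^{-th(B)}x$. Then $x(t)\to0$ as $t\to+\infty$, and
$\|x(t)\|\ge e^{-t\|h(B)\|}\|x\|$ for $t\ge0$. By \eqref{accr},
\[
 \|Px\|^2-\|P^\perp x\|^2
 =-\int_0^\infty\frac{d}{dt}\langle Jx(t),x(t)\rangle\,dt
 \ge2\varepsilon\int_0^\infty\|x(t)\|^2dt
 \ge\frac{\varepsilon}{\|h(B)\|}\,\|x\|^2 .
\]
For $x\in\Ker\Pi$, the trajectory $e^{th(B)}x$ gives the same inequality with
$P$ and $P^\perp$ exchanged. So \eqref{cones} holds for some $\tau<1$, and
Lemma \ref{graph} yields $\|K_0\|<1$ and $\|K_1\|<1$.

Finally, apply what has been proved to $A+(\zeta/k)V$ with $|\zeta|<1$. By
\eqref{incl}, the Riesz projection $\Pi(\zeta)$ can be computed, locally in
$\zeta$, with a fixed contour. It is therefore holomorphic in $\zeta$, and by
\eqref{K} so is $K_0(\zeta)$. We have $K_0(0)=0$ and $\|K_0(\zeta)\|<1$.
Schwarz's lemma gives $\|K_0(\zeta)\|\le|\zeta|$, and the same reasoning
applies to $K_1$. Taking $\zeta=k$ proves Theorem \ref{disks}.\qed

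\section{The sharp constant}\label{s4}

Bohr's inequality bounds a function without low frequencies in terms of its
derivative. It is the source of the factor $\pi/2$ in the linear estimates
quoted above. We need a nonlinear version. Its proof is a classical count of
sign changes, in the spirit of the Sturm--Hurwitz theorem and of H\"ormander's
treatment of Bohr's inequality \cite{hormander}.

\begin{lemma}\label{bohr}
Let $n\ge1$ be an integer and let $0\le\ell<n$. Let $f:\R\to[-1,1]$ be a
$2\pi$-periodic function of class $C^1$. Suppose that its Fourier coefficients
$\hat f(j)$ vanish for $|j|<n$, and that $|f'|\le\ell\sqrt{1-f^2}$. Then
$|f|\le\sin\frac{\pi\ell}{2n}$.
\end{lemma}

\begin{proof}
The function $u=\arcsin f$ is continuous, and $|u'|\le\ell$ wherever
$|u|<\pi/2$. Hence $u$ is $\ell$-Lipschitz on $\R$. If the conclusion fails,
then after a translation and a change of sign we have $u(0)>\pi\ell'/(2n)$ for
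some $\ell'\in(\ell,n)$. Let $w$ be the function of period $2\pi/n$ given by
\[
 w(t)=\ell'\Big(\frac\pi{2n}-|t|\Big),\qquad |t|\le\frac\pi n .
\]
Then $|w|<\pi/2$ and $w(t+\pi/n)=-w(t)$. So $\sin w$ has period $2\pi/n$ and
mean zero. It follows that $F=f-\sin w$ is orthogonal to all trigonometric
polynomials of degree less than $n$.

The function $F$ has the same sign as $u-w$. The latter is strictly monotone on
each of the $2n$ intervals $[j\pi/n,(j+1)\pi/n]$ which make up a period. It is
positive on the two intervals with endpoint $0$, because there
\[
 u(t)-w(t)\ge u(0)-w(0)+(\ell'-\ell)|t|>0 .
\]
Thus $F$ has at most $2n-2$ zeros in a period. Let $t_1,\dots,t_{2m}$ be those
at which it changes sign. The product $q(t)=\prod_j\sin\frac{t-t_j}2$, with
$q=1$ if $m=0$, is a trigonometric polynomial of degree $m<n$. But $Fq$ has
constant sign and only finitely many zeros in a period, so
$\int_0^{2\pi}Fq\,dt\ne0$. This is a contradiction.
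\end{proof}

The next lemma replaces the right-hand side $\pi v/d$ of the general
$\sin2\Theta$ theorem \cite{almo,se14} by its sine. The differential inequality
in the proof is that of Mandelstam and Tamm \cite{mata}.

\begin{lemma}\label{sin}
If $Q$ is an orthogonal projection with $\|AQ-QA\|\le v<d/2$, then
\[
 2\,\|P^\perp QP\|\le\sin(\pi v/d).
\]
\end{lemma}

\begin{proof}
For a large integer $N$, let $G=\lfloor NA\rfloor$ be the integer part of $NA$,
defined by the Borel calculus. Put
\[
 n=\lfloor Nd\rfloor,\qquad \ell=2(Nv+2).
\]
Then $\ell/n\to2v/d<1$, so we may assume that $\ell<n$. The operator $G$
commutes with $P$, and its spectrum is a finite set of integers. Its
eigenvalues on $\Ran P$ differ from those on $\Ker P$ by at least $n$. Since
$\|NA-G\|\le1$, we also have $\|GQ-QG\|\le\ell/2$.

Let $Q_t=e^{itG}Qe^{-itG}$ and $S_t=2Q_t-I$. The derivative $Q_t'$ is
self-adjoint and has norm at most $\ell/2$. Differentiating $Q_t^2=Q_t$ shows
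that it is off-diagonal with respect to $Q_t$. For a unit vector $e$, the
function $g(t)=\langle S_te,e\rangle$ therefore satisfies
\begin{equation}\label{mt}
 |g'|=4\,|\Re\langle Q_t'Q_te,Q_t^\perp e\rangle|
 \le2\ell\,\|Q_te\|\,\|Q_t^\perp e\|=\ell\sqrt{1-g^2}.
\end{equation}

Fix unit vectors $x\in\Ran P$ and $y\in\Ker P$, and let
\[
 f(t)=\Re\langle S_tx,y\rangle=\Re\langle S_0e^{-itG}x,e^{-itG}y\rangle .
\]
Expanding $x$ and $y$ in eigenvectors of $G$, we see that $f$ is a
trigonometric polynomial with no frequency of modulus less than $n$. Moreover
$f=\frac12(g_+-g_-)$, where $g_\pm$ corresponds to $e=(x\pm y)/\sqrt2$. By
\eqref{mt} and the concavity of the even function $\sqrt{1-s^2}$,
\[
 |f'|\le\frac\ell2\Big(\sqrt{1-g_+^2}+\sqrt{1-g_-^2}\Big)\le\ell\sqrt{1-f^2}.
\]
Lemma \ref{bohr} gives $2\Re\langle Qx,y\rangle=f(0)\le\sin\frac{\pi\ell}{2n}$.
We conclude by taking the supremum over $x$ and $y$ and letting $N\to\infty$.
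\end{proof}

\begin{proof}[Proof of the estimates of Theorem \ref{main} for bounded $A$]
We may assume that $v>0$. Let $\Pi$ be the Riesz projection of $B$ for
$\sigma_v$. By Theorem \ref{disks} with $\rho=d/2$, the subspace $\Ran\Pi$ is
the graph of an operator $K:\Ran P\to\Ker P$ with $\|K\|=\tan\theta$ and
$\theta<\pi/4$.

Let $Q$ be the orthogonal projection onto $\Ran\Pi$. This subspace is invariant
under $B$, so $Q^\perp AQ=-Q^\perp VQ$. As $A$ is self-adjoint,
\[
 \|AQ-QA\|=\|Q^\perp AQ-QAQ^\perp\|=\|Q^\perp AQ\|\le v .
\]
On $\Ran P$ we have $P^\perp QP=K(I+K^*K)^{-1}$. Since $s/(1+s^2)$ increases on
$[0,1]$, Lemma \ref{sin} yields
\[
 \sin2\theta=\frac{2\|K\|}{1+\|K\|^2}=2\,\|P^\perp QP\|\le\sin\frac{\pi v}d .
\]
Both $2\theta$ and $\pi v/d$ lie in $[0,\pi/2)$, so $\theta\le\pi v/(2d)$. The
same argument applies to $\Ker\Pi$. Thus \eqref{cones} holds with
$\tau=\tan\frac{\pi v}{2d}$, and \eqref{K} gives
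$\|\Pi\|\le1/\cos(\pi v/d)$.
\end{proof}

\section{End of the proof of Theorem \ref{main}}\label{s5}

\begin{proof}[Proof for unbounded $A$]
Fix $a_0\in\sigma$ and $b_0\in\Sigma$. Let $\chi_n(\lambda)=\lambda$ for
$|\lambda|\le n$. For $|\lambda|>n$, let $\chi_n(\lambda)=a_0$ if
$\lambda\in\sigma$, and $\chi_n(\lambda)=b_0$ if $\lambda\in\Sigma$. The
bounded operator $A_n=\chi_n(A)$ has its spectrum in $\sigma\cup\Sigma$, and
its spectral projection for $\sigma$ is $P$. Also, $A_nx\to Ax$ for
$x\in\dom A$. By Section \ref{s4}, the Riesz projections $\Pi_n$ of
$B_n=A_n+V$ for $\sigma_v$ satisfy \eqref{cones} with
$\tau=\tan\frac{\pi v}{2d}$, and they are uniformly bounded.

Consider the set
\[
 Y=\{z\in\C:\ \dist(\Re z,\sigma)\le d/2,\ |\Im z|\le d/2\}.
\]
It is a locally finite union of disjoint rectangles, of width at least $d$, and
of at most two half-strips. It contains $\sigma_v$ in its interior and does not
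meet $\Sigma_v$. Its positively oriented boundary $\Gamma$ is at distance at
least $d/2$ from $\spec(A)$. Hence, for $z\in\Gamma$ and for $z=z_0:=id$, the
resolvents $R_n(z)=(z-B_n)^{-1}$ and $R(z)=(z-B)^{-1}$ have norm at most
$(d/2-v)^{-1}$. At these points
\[
 R_n(z)-R(z)=R_n(z)(A_n-A)R(z)\longrightarrow0\quad\text{strongly}.
\]
We have $\int_\Gamma|z_0-z|^{-2}|dz|<\infty$, and Cauchy's formula gives
\[
 \Pi_nR_n(z_0)^2=\frac1{2\pi i}\int_\Gamma(z_0-z)^{-2}R_n(z)\,dz .
\]
By dominated convergence, $\Pi_nR_n(z_0)^2$ converges strongly. So
$\Pi_nR(z_0)^2$ converges strongly as well. Since $R(z_0)^2$ has dense range,
$\Pi_n$ converges strongly to a bounded idempotent $\Pi$, which commutes with
$R(z_0)$.

The inequalities \eqref{cones} for $\Pi_nx$ and $x-\Pi_nx$ pass to the limit.
Lemma \ref{graph} now gives \eqref{angles} and the bound for $\|\Pi\|$.

It remains to locate the spectra of the parts $B'$ and $B''$ of $B$ in
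$\Ran\Pi$ and $\Ker\Pi$. Both lie in $\sigma_v\cup\Sigma_v$. The function
$F_n(z)=(z-B_n|_{\Ran\Pi_n})^{-1}\Pi_n$ is holomorphic outside $\sigma_v$ and
tends to $0$ at infinity. On $\Gamma$ it is bounded by a constant $M$
independent of $n$. By the maximum principle, $\|F_n(z)\|\le M$ outside $Y$.
For $z\in\Sigma_v$ and $x\in\dom A$, this gives
$\|\Pi_nx\|\le M\|(z-B_n)x\|$, and in the limit
\[
 \|\Pi x\|\le M\|(z-B)x\| .
\]
So $B'$ has no approximate eigenvalue in $\Sigma_v$. If $\spec(B')$ met
$\Sigma_v$, it would have a boundary point there, because
$\dist(\sigma_v,\Sigma_v)>0$. Such a point is an approximate eigenvalue. Hence
$\spec(B')\subset\sigma_v$. The same argument, with $I-\Pi_n$ and the interior
of $Y$, shows that $\spec(B'')\subset\Sigma_v$.

If $V$ is self-adjoint, the projections $\Pi_n$ are orthogonal, and so is
$\Pi$. The location of the two spectra then identifies $\Pi$ with $Q$.
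\end{proof}

\begin{proof}[Proof that equality occurs]
By scaling we may take $d=1$. Let
\[
 U=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
 \Omega=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
On $H=L^2([0,\pi];\C^2)$, let $Au=-iu'$, with domain the functions
$u\in H^1$ such that $u(\pi)=Uu(0)$. The first component contributes the
spectrum $\sigma=2\Z$, and the second contributes $\Sigma=2\Z+1$. The
projection $P$ is multiplication by $\frac12(I+U)$.

For $0<v<1/2$, let $\mathcal W$ be multiplication by the rotation
$e^{v(s-\pi/2)\Omega}$, where $s\in[0,\pi]$ is the variable. Since
$U\Omega=-\Omega U$, this unitary operator preserves $\dom A$. Moreover
\[
 \mathcal WA\mathcal W^*=A+V,\qquad V=iv\,\Omega=V^*,\qquad\|V\|=v .
\]
Thus $Q=\mathcal WP\mathcal W^*$, and
\[
 \|P-Q\|=\max_{0\le s\le\pi}|\sin(v(s-\pi/2))|=\sin(\pi v/2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
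For (a), apply Theorem \ref{main} to $V-\frac12(m+M)I$, whose norm is at most
$\frac12(M-m)$.

For (b) we use the spectral enclosure of \cite{kmm07}. It states that, if $W$
is self-adjoint and off-diagonal with $\|W\|=t$, then $\spec(A+W)$ lies within
distance
\[
 \delta(t)=\sqrt{t^2+d^2/4}-d/2
\]
of $\spec(A)$. Here is a short proof, valid for unbounded $A$. Let
$\lambda\in\R$ with $s=\dist(\lambda,\spec(A))>\delta(t)$. Suppose first that
$\lambda$ lies in a mixed gap, say with left endpoint in $\sigma$. Then
\[
 \dist\big(\lambda,\spec(A-\tfrac d2J)\big)\ge s+\tfrac d2,\qquad
 \|W+\tfrac d2J\|=\delta(t)+\tfrac d2,
\]
so $A+W-\lambda$ is invertible. Otherwise, one of the two sets, say $\Sigma$,
is at distance at least $s+d$ from $\lambda$. The Schur complement of
$A+W-\lambda$ on $\Ran P$ then differs from $(A-\lambda)|_{\Ran P}$ by an
operator of norm at most $t^2/(s+d)<s$. Again $A+W-\lambda$ is invertible.

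Now let $v=\|V\|$. By Theorem \ref{main}, we may assume that
$d/2\le v<(3-\sqrt2)d/2$. As $t\uparrow d/2$, we have
$d-2\delta(t)\to(2-\sqrt2)d$. We can therefore choose $t\in(0,d/2)$ with
\[
 v-t<\tfrac12\big(d-2\delta(t)\big).
\]
Put $\tilde A=A+(t/v)V$, and let $\tilde P$ be its spectral projection for
$\sigma_t$. Theorem \ref{main} gives $\theta(\Ran P,\Ran\tilde P)<\pi/4$. The
two parts of $\spec(\tilde A)$ lie within $\delta(t)$ of $\sigma$ and $\Sigma$
respectively, so their distance is at least $d-2\delta(t)$.

We apply Theorem \ref{main} once more, to $\tilde A$ and the perturbation
$(1-t/v)V$ of norm $v-t$. The resulting parts of $\spec(A+V)$ lie within
$\delta(t)+v-t<d/2$ of $\sigma$ and $\Sigma$ respectively. The resulting
projection is thus $Q$, and $\theta(\Ran\tilde P,\Ran Q)<\pi/4$. By the
triangle inequality, $\theta(\Ran P,\Ran Q)<\pi/2$.
\end{proof}

\end{document}
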